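\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Gm{\mathbb{G}_\mathrm{m}}
\newcommand\Adele{\mathbf{A}}
\newcommand\br{\mathscr{B}}
\newcommand\e{\mathrm{e}}
\newcommand\qq{\mathbf{q}}
\newcommand\fq{\mathfrak{q}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{The Loughran--Smeets conjecture in many variables}
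\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the everywhere locally soluble members of a family of varieties parametrised by $\PP^n_\QQ$. We prove the order of magnitude conjectured by Loughran and Smeets whenever the non-split fibres in codimension one lie over a strict normal crossings divisor and $n$ is large in terms of its degree. The bound on $n$ is independent of the fibres and of the covers which split them. In particular, Serre's upper bound for zero-loci of Brauer classes is sharp for every finite group of classes ramified along such a divisor. The proof uses friable values of forms and van der Corput differencing inside their level sets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How many varieties in a family have a rational point, or at least a point everywhere locally? For conics, and more generally for Brauer classes of order $2$, Serre \cite{Ser90} gave an upper bound by the large sieve and asked whether it is of the true order of magnitude.

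Loughran and Smeets \cite{LS16} extended the bound and the question to all families. By a \emph{fibration} we mean a dominant morphism $\pi:Y\to\PP^n_\QQ$, with $Y$ smooth, proper and integral, such that the generic fibre is geometrically integral and the fibre over each codimension one point has a component of multiplicity one. Put
$$N_{\mathrm{loc}}(\pi,B)=\#\{x\in\PP^n(\QQ): H(x)\le B,\ Y_x(\Adele_\QQ)\neq\emptyset\},$$
where $H$ is the usual height. For a codimension one point $D$, the Galois group of $\QQ(D)$ acts through a finite group on the geometric components of multiplicity one of $Y_D$. Let $\delta_D(\pi)$ be the proportion of elements of this group which fix a component. By \cite[Thm.~1.2]{LS16},
\begin{equation}\label{eq:upper}
N_{\mathrm{loc}}(\pi,B)\ll \frac{B^{n+1}}{(\log B)^{\Delta(\pi)}},\qquad \Delta(\pi)=\sum_{D}\big(1-\delta_D(\pi)\big).
\end{equation}
Conjecture 1.6 of \cite{LS16} predicts that this is sharp once one fibre is everywhere locally soluble. A leading constant is proposed in \cite{LRS}.

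The conjecture holds if $\Delta(\pi)=0$ \cite[Thm.~1.3]{LS16}. Loughran and Matthiesen \cite{LM} treated fibrations over $\PP^1$ whose non-split fibres lie over rational points. The other known cases concern special fibres. They include conics and their products \cite{Hoo93,Guo95,Hoo07,Sof16,LRS,CKR}, Fermat curves \cite{KPSS}, and algebraic Brauer classes on anisotropic tori \cite{Lou18}. Our starting point is the work of Loughran, Takloo-Bighash and Tanimoto \cite{LTT}, who handled algebraic classes on adjoint semi-simple groups. The results closest to ours use the circle method. With sufficiently many variables, Destagnol, Lyczak and Sofos \cite{DLS} proved asymptotic formulae for generalised Ch\^atelet varieties. Sofos \cite{Sof26} did so for sums of quaternion symbols $\sum(f_i,g_i)$ whose entries form a non-singular system of one degree.

To our knowledge, in every known case with $\Delta(\pi)>0$ the fibre $Y_D$ is split by a number field together with roots of a few explicit functions. For a general fibration with $n\geq 2$, the splitting field is an arbitrary finite extension of $\QQ(D)$. It may be non-abelian and branched along a divisor of any degree. Our first result places no restriction on it.

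\begin{theorem}\label{thm:LS}
For every $d\geq1$ there is an integer $n_0(d)$ with the following property. Let $D\subset\PP^n_\QQ$ be a divisor of degree $d$ such that either
\begin{enumerate}
\item $D$ has strict normal crossings and $n\ge n_0(d)$, or
\item $D$ is a union of linearly independent hyperplanes defined over $\QQ$.
\end{enumerate}
Let $\pi:Y\to\PP^n_\QQ$ be a fibration with $\delta_{D'}(\pi)=1$ for all codimension one points $D'\notin D$. If some smooth fibre is everywhere locally soluble, then
$$N_{\mathrm{loc}}(\pi,B)\asymp\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}\qquad\text{as }B\to\infty.$$
\end{theorem}

In the setting of Serre and of \cite{LTT} this gives the following. The classes may have any order and may be transcendental.

\begin{corollary}\label{cor:Serre}
Let $U\subset\PP^n_\QQ$ be open, and let $\br\subset\Br U$ be a finite subgroup which is unramified outside a divisor $D=\bigcup D_i$ as in Theorem \ref{thm:LS}. Let $U(\QQ)_\br$ be the set of points at which all elements of $\br$ vanish. If it is non-empty, then
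$$\#\{x\in U(\QQ)_\br:H(x)\le B\}\asymp \frac{B^{n+1}}{(\log B)^{\Delta(\br)}},\qquad \Delta(\br)=\sum_i\Big(1-\frac1{|\partial_{D_i}(\br)|}\Big).$$
\end{corollary}

In \cite{LTT} one counts the points at which a form, the determinant, is a norm from a fixed cyclic field. Our method allows a non-Galois field which moves with the point. Let $g_0,\dots,g_e\in\ZZ[x_0,\dots,x_n]$ be forms of a common degree, which may be arbitrarily large. When the binary form $g_x=\sum_j g_j(x)s^{e-j}t^j$ is separable, let $K_x$ be the \'etale algebra which it defines.

\begin{corollary}\label{cor:norm}
Let $F$ be a non-singular form of degree $d$ over $\QQ$, with $e\mid d$ and $n\ge n_0(d)$. Suppose that $g_x$ is separable with Galois group $S_e$ at the generic point of $F=0$, and has a simple root for all $x$ outside a closed set of codimension two. If $F(x)$ is a norm from $K_x^\times$ for one $x\in\PP^n(\QQ)$, then the number of such $x$ with $H(x)\le B$ is
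$$\asymp B^{n+1}/(\log B)^{\Delta_e},$$
where $\Delta_e$ is the proportion of elements of $S_e$ whose cycle lengths have a common prime factor.
\end{corollary}

What we really need from $D$ is that it has large rank. Let $F_1,\dots,F_r$ define the irreducible components of $D$ over $\QQ$. Let $W\subset\Aff^{n+1}$ be the locus where their Jacobian matrix has rank less than $r$, and let $\sigma(D)$ be the codimension of $W$, with $\sigma(D)=\infty$ if $W=\emptyset$. We can also take a Brauer--Manin obstruction on the fibres into account.

\begin{theorem}\label{thm:BM}
There is a non-decreasing function $\sigma_0$ with the following property. Let $D\neq\emptyset$ be a reduced divisor with $\sigma(D)\ge\sigma_0(\deg D)$, and let $\pi$ be a fibration with $\delta_{D'}(\pi)=1$ for all $D'\notin D$. Let $\mathscr A\subset\Br\pi^{-1}(\PP^n\setminus D)$ be a finite subgroup. If $Y_{x}(\Adele_\QQ)^{\mathscr A}\ne\emptyset$ for one smooth fibre with $x\notin D$, then
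$$\#\{x\in\PP^n(\QQ)\setminus D: H(x)\le B,\ Y_x(\Adele_\QQ)^{\mathscr A}\ne\emptyset\}\asymp\frac{B^{n+1}}{(\log B)^{\Delta(\pi)}}.$$
\end{theorem}

A thin set contains $O(B^{n+1/2}\log B)$ points of height at most $B$ \cite[\S13.1]{Ser97}. So if $\mathscr A$ gives the only obstruction to the Hasse principle on the fibres outside a thin set, then the number of fibres with a rational point has this same order.

We do not obtain asymptotic formulae, and our $\sigma_0(d)$ is very large. A statement with no hypothesis on the rank would contain the conjecture for all fibrations over $\PP^1$, by taking cones.

All these results follow from Theorem \ref{thm:main}, which restricts the Frobenius class of $x\bmod p$ in a given cover of $F_i=0$, for all primes $p\mid F_i(x)$ at once. Small primes are controlled by congruences. The difficulty lies with the large ones, since $x$ is far smaller than their product. For a lower bound we may ask that $F_i(x)$ be a small number times a bounded number of primes, each a small power of $B$. We then split the cover into three layers, according to its ramification.
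\begin{itemize}
\item The top layer is geometrically connected on the generic level set of $(F_1,\dots,F_r)$. We remove the primes one at a time by differencing \emph{inside a level set}, and count the resulting cubes by the circle method. The cover enters only through a final sum over a finite field. This is why $\sigma_0$ does not depend on it.
\item The middle layer depends only on the values $F_j(x)$, but is not of Kummer type. It oscillates in bilinear sums.
\item The bottom layer is of Kummer type. It oscillates except for the terms governed by quadratic reciprocity, and we arrange for all of these to be positive.
\end{itemize}
The differencing is the $q$-analogue of van der Corput's method of Heath-Brown \cite{HB78} and Graham--Ringrose \cite{GR90}, developed for trace functions in \cite{WX}. Its use on a sparse set is in the spirit of the generalised von Neumann theorem of Green and Tao \cite{GT08}. Gowers norms of trace functions of one variable were estimated in \cite{FKM}. The passage from sums over $x$ to sums over the values of the forms also underlies \cite{DLS,Sof26}.

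Section \ref{sec:rank} collects the geometry of forms of large rank, and \S\ref{sec:covers} contains the estimates over finite fields. The differencing is carried out in \S\ref{sec:circle}. We state and prove Theorem \ref{thm:main} in \S\ref{sec:main}, and deduce the results above in \S\ref{sec:apps}.

\subsection{Notation and conventions}
Throughout, $N=n+1\geq 2$ and $F=(F_1,\dots,F_r)$ is a system of integral forms in $N$ variables, of degrees $d_i\ge1$ with sum $d$. We keep the notation $W$ and $\sigma$ for its Jacobian locus and the codimension of that locus. Thus $\sigma=\infty$ exactly when the $F_i$ are independent linear forms. Lower bounds imposed on $\sigma$ depend only on the parameters named, and never on $N$. Implied constants may depend on all fixed data, and $B$ is always large.

A strict normal crossings divisor is one whose irreducible components over $\QQ$ are smooth and meet transversally. A fibre is called smooth if $\pi$ is smooth along it. We fix integral models of all varieties and covers away from finitely many primes. We write $\e(t)=e^{2\pi it}$, $[j]=\{1,\dots,j\}$, and $\|t\|$ for the distance from $t$ to $\ZZ$.

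\section{Forms of large rank}\label{sec:rank}

\subsection{Level sets}
We work over an algebraically closed field of characteristic $0$. Call a system of forms \emph{$s$-regular} if every non-trivial linear combination of members of the same degree has critical locus of codimension at least $s$. The system $F$ is $\sigma$-regular.

\begin{lemma}\label{lem:regular}
Let $P_1,\dots,P_R$ be non-constant polynomials on $\Aff^M$ whose leading forms are $s$-regular, with $s\ge2R+2$. Then their Jacobian matrix has rank $R$ outside a set of codimension greater than $s-R$. Every fibre of $P:\Aff^M\to\Aff^R$ is integral of dimension $M-R$.
\end{lemma}
\begin{proof}
This is clear if all $P_j$ are linear, so we may assume that $M\ge s$. Let $g=\sum\beta_jP_j$ with $\beta\neq0$. Its leading form $g^*$ is a non-trivial combination of leading forms of one degree. The points at infinity of the critical locus of $g$ are critical for $g^*$, so this locus has codimension at least $s$. Letting $\beta$ vary in $\PP^{R-1}$ proves the first claim. It applies to the leading forms as well.

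It follows that the homogenisations of the $P_j-\mu_j$ cut out a complete intersection of positive dimension which is regular in codimension one. This is connected and normal, hence integral. It does not lie at infinity, because the leading forms also cut out a complete intersection.
\end{proof}

\begin{lemma}\label{lem:sc}
If $\sigma\ge 2r+2$, then $F^{-1}(u)\setminus W$ is connected and has no non-trivial connected finite \'etale cover, for every $u\in\CC^r$.
\end{lemma}
\begin{proof}
In the linear case it is an affine space. Otherwise it is smooth and irreducible by Lemma \ref{lem:regular}. Let $V$ be its intersection with a general affine subspace of dimension $r+2$. By Bertini's theorem \cite[Thm.~6.3]{Jou}, a given connected cover remains connected over $V$. As $\sigma>r+2$, the subspace avoids $W$, also at infinity. So the closure of $V$ is a smooth complete intersection surface, transverse to the hyperplane at infinity. Hence $V$ is the Milnor fibre of the cone over its curve at infinity. This cone is an isolated complete intersection singularity of dimension two, so $V$ is homotopy equivalent to a bouquet of $2$-spheres by Hamm's theorem \cite{Hamm}.
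\end{proof}

\subsection{Cubes}
A \emph{$j$-cube} is a point $z=(x,h_1,\dots,h_j)\in\Aff^{N(j+1)}$. Its vertices are $z_\omega=x+\sum_{s\in\omega}h_s$ for $\omega\subset[j]$. For $\tau\subset[j]$ put
$$P_{i,\tau}(z)=\sum_{\omega\subset\tau}(-1)^{|\tau\setminus\omega|}F_i(z_\omega).$$
Every monomial of this form involves each $h_s$ with $s\in\tau$, so it vanishes if $|\tau|>d_i$. Let $P$ be the system of the $P_{i,\tau}$ with $|\tau|\le d_i$, and let $R\le 2^jr$ be their number. All vertices of $z$ lie in $F^{-1}(m)$ if and only if $P_{i,\emptyset}(z)=m_i$ and $P_{i,\tau}(z)=0$ for all $i$ and all $\tau\ne\emptyset$.

\begin{lemma}\label{lem:cubes}
The system $P$ is $\sigma$-regular. Let $\mathscr C_j$ be the scheme defined by the $P_{i,\tau}$ with $\tau\neq\emptyset$. If $\sigma\ge2R+2$, then the projection $x:\mathscr C_j\to\Aff^N$ is flat with geometrically integral fibres.
\end{lemma}
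\begin{proof}
Let $g=\sum\beta_{i,\tau}P_{i,\tau}$ be a non-trivial combination of members of degree $e$. Choose $\tau$ minimal such that $g_\tau=\sum_i\beta_{i,\tau}F_i\ne0$. Consider the $N$-dimensional subspace on which $x=h_s=\xi$ for $s\in\tau$, and $h_s=0$ for $s\notin\tau$. There $g=\kappa g_\tau(\xi)$, where $\kappa>0$ is the $|\tau|$th forward difference of $t^e$ at $t=1$. The critical locus of $g$ is empty or a cone, and it meets this subspace in codimension at least $\sigma$. So it has codimension at least $\sigma$.

The same argument with $x=0$ and $t=0$ shows that the forms $P_{i,\tau}(0,h)$ with $\tau\ne\emptyset$ are $\sigma$-regular. For each fixed $x$, they are the leading forms of the $P_{i,\tau}(x,h)$. By Lemma \ref{lem:regular} all fibres are integral of the expected dimension. Hence $\mathscr C_j$ is a relative complete intersection, and is flat.
\end{proof}

\section{Covers and Frobenius elements}\label{sec:covers}

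\subsection{Cancellation from ramification}
We use the following standard consequence of the Lang--Weil estimates. Take a connected Galois \'etale cover, with group $\Gamma$, of a smooth geometrically integral variety $V$ over $\QQ$. Let $\Gamma^{\mathrm{geo}}\subset \Gamma$ be its geometric monodromy group and let $f$ be a class function. For large primes $q$, the mean of $f(\Frob_v)$ over $v\in V(\FF_q)$ is within $O(q^{-1/2})$ of the mean of $f$ over a coset of $\Gamma^{\mathrm{geo}}$. This coset is a Frobenius element at $q$ in $\Gamma/\Gamma^{\mathrm{geo}}$.

Now let $V$ be as above, and take a connected Galois \'etale cover with group $G$ of a dense open set $U\subset V$. Let $\mathscr D$ be a set of prime divisors of $V$, and let $J\subset G$ be the normal subgroup generated by their inertia groups. Let $f$ be a class function on $G$ with mean zero on each coset of $J$. Put $t(v)=f(\Frob_v)$ on $U(\FF_q)$, and $t(v)=0$ elsewhere.

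\begin{lemma}\label{lem:monodromy}
Let $V'$ be geometrically integral and let $\phi_0,\dots,\phi_l:V'\to V$ be morphisms. Suppose that $\phi_0$ is flat and surjective with geometrically integral fibres. Suppose that $\phi_1,\dots,\phi_l$ are dominant on $\phi_0^{-1}(E)$ for every $E\in\mathscr D$. Then
$$\sum_{z\in V'(\FF_q)}t(\phi_0(z))\cdots t(\phi_l(z))\ll q^{\dim V'-1/2}.$$
\end{lemma}
\begin{proof}
We may assume that $\mathscr D\neq\emptyset$, since otherwise $f=0$. Over a smooth dense open subset of $V'$, the pull-backs of the cover have a joint monodromy group $\Gamma\subset G^{l+1}$. It surjects onto the first factor, as the generic fibre of $\phi_0$ is geometrically integral. For $E\in\mathscr D$, the divisor $\phi_0^{-1}(E)$ is reduced and irreducible, and $\phi_1,\dots,\phi_l$ send its generic point into $U$. Its inertia group is therefore $I_E\times1\times\dots\times1$, with $I_E$ an inertia group of $E$. Taking conjugates gives $J\times1\times\dots\times1\subset\Gamma^{\mathrm{geo}}$. So $f(g_0)\cdots f(g_l)$ has mean zero on every coset of $\Gamma^{\mathrm{geo}}$.
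\end{proof}

\subsection{The three layers}\label{sec:layers}
Assume that $\sigma\ge2r+2$, so that each $D_i=\{F_i=0\}\subset\PP^n$ is geometrically integral. Let $Z\subset\PP^n$ be closed of codimension at least two, containing the singular locus of $D=\bigcup D_i$. Let $E_i\to D_i\setminus Z$ be connected Galois \'etale covers, with groups $G_i$.

Fix $i$, and consider
$$\widehat D_i=\{x\in\Aff^N\setminus W:F_i(x)=0,\ F_j(x)\ne0\text{ for }j\ne i\},\qquad \phi=(F_j)_{j\ne i}:\widehat D_i\to T=\Gm^{r-1}.$$
The cover $E_i$ pulls back to a connected cover of a dense open subset of $\widehat D_i$. Let $J_{ii}\subset G_i$ be generated by the inertia groups of the prime divisors of $\widehat D_i$ which dominate $T$. By purity of the branch locus, the quotient cover with group $G_i/J_{ii}$ is \'etale over the generic fibre of $\phi$. By Lemma \ref{lem:sc}, it is the pull-back of a Galois \'etale cover of a dense open set $T^\circ\subset T$.

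For $j\ne i$, let $J_{ij}/J_{ii}$ be generated by the inertia groups of the prime divisors of $T$ which are not stable under scaling the coordinate $u_j$. Let $J_i$ be the product of the normal subgroups $J_{i1},\dots,J_{ir}$. No divisor is stable under all scalings, so the quotient cover with group $G_i/J_i$ is \'etale over $T$. It is therefore trivialised by some number field $L$ and some $\ell$th power map. Thus, for large $q$,
\begin{equation}\label{eq:Kummer}
\Frob_u\in J_i/J_{ii}\quad\text{if $q$ splits completely in $L$ and all } u_j\in\FF_q^{\times\ell}.
\end{equation}
We choose $L$ and $\ell$ to work for all $i$. We may later enlarge $L$, and replace $\ell$ by a multiple.

Let $\widehat Z\subset\Aff^N$ be a closed set of codimension at least two which contains the origin, $W$, the cone over $Z$, and $\phi^{-1}(T\setminus T^\circ)$ for each $i$.

For a normal subgroup $J$ put $\epsilon_J=\mathbf 1_J/|J|$. Pass from $1$ to $J_{ii}$, and then to $J_i$ by adjoining the $J_{ij}$ one at a time. Taking successive differences of the $\epsilon_J$ gives
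\begin{equation}\label{eq:decomp}
\mathbf 1_{\{1\}}=\epsilon_{J_i}+\sum_{j=1}^rf_{ij}.
\end{equation}
Here $f_{ij}$ is a real class function, bounded by $1$, with mean zero on each coset of $J_{ij}$. For $j\neq i$ it factors through $G_i/J_{ii}$. Define
\begin{align*}
t_{ii}(x;q)&=f_{ii}(\Frob_x)&&\text{for } x\in(\widehat D_i\setminus\widehat Z)(\FF_q),\\
t_{ij}(u;q)&=f_{ij}(\Frob_u)&&\text{for } u\in T^\circ(\FF_q),\ j\ne i,
\end{align*}
and extend these by zero to $\FF_q^N$ and $\FF_q^{r-1}$ respectively.

\subsection{Uniformity}
Let $l\ge1$. For real functions $t$ on $\FF_q^N$ and $t'$ on $\FF_q$, put
$$\Gamma_l(t,m)=q^{R-N(l+1)}\sum_{z}\prod_{\omega\subset[l]}t(z_\omega),\qquad \Gamma_l(t')=q^{-l-1}\sum_{z\in\FF_q^{l+1}}\prod_{\omega\subset[l]}t'(z_\omega).$$
The first sum is over the $l$-cubes with all vertices in $F^{-1}(m)(\FF_q)$, and $R$ is the number of their defining equations. Both quantities are positive multiples of powers of Gowers norms, so they are non-negative.

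\begin{proposition}\label{prop:uniform}
Suppose that $\sigma\ge2^{l+1}r+2$.
\begin{enumerate}
\item The mean of $\Gamma_l(t_{ii}(\cdot\,;q),m)$, over all $m$ with $m_i=0$ and $m_j\in\FF_q^\times$ for $j\ne i$, is $O(q^{-1/2})$.
\item Let $j\ne i$ and write $u=(u_j,u')$. The mean of
$$\Gamma_l\big(y\mapsto t_{ij}(vy,u';q)\,t_{ij}(v'y,u';q)\big)$$
over $v,v'\in\FF_q^\times$ and $u'\in(\FF_q^\times)^{r-2}$ is $O(q^{-1/2})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Both parts follow from Lemma \ref{lem:monodromy}. For (1), let $V=\widehat D_i$, let $V'\subset\mathscr C_l$ consist of the cubes with all vertices in $V$, and use the vertex maps, with $\phi_0(z)=x$. Lemma \ref{lem:cubes} gives the hypothesis on $\phi_0$, and shows that $V'$ is geometrically integral of dimension $N(l+1)-R+r-1$. Let $\omega\ne\emptyset$. Any two points $x,x'$ in one fibre of $\phi$ occur as $z_\emptyset,z_\omega$: take $h_s=x'-x$ for one $s\in\omega$, and the other $h_s$ zero. So if $E$ dominates $T$, then $z_\omega$ is dominant on $\phi_0^{-1}(E)$.

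For (2), let $V=T$. Let $V'$ be the open set of points $(v,v',u',z)$ of affine space at which $v,v'$, the coordinates of $u'$ and all $z_\omega$ are non-zero. Use the maps $(vz_\omega,u')$ and $(v'z_\omega,u')$, with $\phi_0=(vz_\emptyset,u')$. A divisor $E$ which is not stable under scaling $u_j$ dominates the space of $u'$. On $\phi_0^{-1}(E)$ the variables $v'$ and $h_s$ are free, so all the other maps are dominant there.
\end{proof}

\section{The circle method}\label{sec:circle}

\subsection{Exponential sums}
Fix $j\ge0$ and let $q_1,\dots,q_j\le B^{1/2}$ be positive integers. Put
$$B_0=B,\quad B_s=B/q_s,\quad \mathsf V=\prod_{s=0}^jB_s^N,\quad q_\tau=\prod_{s\in\tau}q_s,\quad \Lambda_{i,\tau}=B^{d_i}/q_\tau.$$
For $y=(y_0,\dots,y_j)\in\ZZ^{N(j+1)}$ write $\bar y=(y_s/B_s)_s$. The forms
$$\tilde P_{i,\tau}(y)=q_\tau^{-1}P_{i,\tau}(y_0,q_1y_1,\dots,q_jy_j)=\Lambda_{i,\tau}P_{i,\tau}(\bar y)$$
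have integer coefficients. Fix a smooth compactly supported real function $w$. For $\psi$ periodic modulo $M$ with $|\psi|\le1$, and $\alpha\in(\RR/\ZZ)^R$, put
$$S(\alpha)=\sum_yw(\bar y)\psi(y)\e(\alpha\cdot\tilde P(y)).$$
All estimates below are uniform in $q_s$, $M$ and $\psi$.

Let $\mathfrak M(\Theta)$ be the set of $\alpha=\beta+(\gamma_{i,\tau}/\Lambda_{i,\tau})$ with $|\gamma_{i,\tau}|\le\Theta$ and $uM^{d!}\beta\in\ZZ^R$ for some positive integer $u\le\Theta$. Suppose that $\Theta,M^{d!}\le B^{1/10}$. Then the boxes around distinct centres $\beta$ are disjoint, and on them Poisson summation gives, for every $C$,
\begin{equation}\label{eq:major}
S(\alpha)=\mathsf V s_\psi(\beta)I(\gamma)+O(B^{-C}),\qquad I(\gamma)=\int w(z)\e(\gamma\cdot P(z))\,\mathrm dz.
\end{equation}
Here $s_\psi(\beta)$ is the mean value of the periodic function $\psi(y)\e(\beta\cdot\tilde P(y))$.

The next lemma follows Birch \cite{Bir}, with a descent on the degree as in \cite{BHB}. We give the proof because we need uniformity in the $q_s$.

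\begin{lemma}\label{lem:Weyl}
Let $K\ge1$, and let $\sigma$ be large in terms of $d,j,K$. Fix any $\theta>0$, and suppose that $B^\theta\le\Theta\le B^{1/10}$ and $M^{d!}\le B^{1/10}$. Then $|S(\alpha)|\le\Theta^{-K}\mathsf V$ for $\alpha\notin\mathfrak M(\Theta)$.
\end{lemma}
\begin{proof}
Suppose that $|S(\alpha)|>\Theta^{-K}\mathsf V$. Put $\Theta_0=\Theta^\varepsilon$, with $\varepsilon$ small in terms of $d$ and $j$. We prove the following for $e=d,\dots,1$ in turn.

\smallskip
$(*_e)$ \emph{There are $\Theta_1=\Theta_0^{O_{d,j}(1)}$ and a positive integer $u\le\Theta_1$ such that, with $\fq=uM^{d!/e!}$, every $\alpha_{i,\tau}$ with $d_i>e$ lies within $\Theta_1/\Lambda_{i,\tau}$ of $\fq^{-1}\ZZ$.}
\smallskip

This is trivial for $e=d$. Assume it for some $e\ge2$. Split the sum into pieces $y=y^*+\fq y'$, in which the block $y'_s$ runs over a cube of side $B_s'=\lfloor B_s/(\fq\Theta_1)\rfloor$. On one piece the mean of the summand has modulus $\gg\Theta^{-K}$. There $\psi$ is constant. The weight and the forms of degree greater than $e$ contribute a smooth function of $(y'_s/B'_s)_s$ with bounded derivatives. Expanding this in a Fourier series, we find a real polynomial $g(y')$ of degree at most $e$ such that the mean of $\e(g)$ has modulus $\gg\Theta^{-K}$. Its part of degree $e$ is $\fq^e\sum_{d_i=e}\sum_\tau\alpha_{i,\tau}\tilde P_{i,\tau}(y')$.

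If no $d_i$ equals $e$, then $(*_{e-1})$ is immediate. Otherwise fix $\tau$ with $|\tau|\le e$. Let $s_1,\dots,s_e$ list each element of $\tau$ once and the index $0$ exactly $e-|\tau|$ times, with $B'_{s_e}$ largest. Let $\Phi_i$ be the $e$th derivative of $F_i$, a symmetric multilinear form. The mixed derivative of $\tilde P_{i,\tau'}$ in the blocks $s_1,\dots,s_e$ is $\Phi_i$ if $\tau'=\tau$, and is zero otherwise.

Apply Weyl differencing in the blocks $s_1,\dots,s_{e-1}$ and sum the resulting linear phase over the block $s_e$, as in \cite[\S2]{Bir}. This shows that a proportion $\gg\Theta^{-2^eK}$ of the integer tuples $(\xi_1,\dots,\xi_{e-1})$ with $|\xi_l|<B'_{s_l}$ satisfy
\begin{equation}\label{eq:multilinear}
\Big\|\fq^e\sum_{d_i=e}\alpha_{i,\tau}\Phi_i(\xi_1,\dots,\xi_{e-1},\mathbf e)\Big\|<\rho\quad\text{for all standard basis vectors }\mathbf e,
\end{equation}
with $\rho=1/B'_{s_e}$. Davenport's shrinking lemma \cite[Lem.~12.6]{Dav} concerns the number of $\xi\in\ZZ^N$ with $|\xi|<B'$ and $\|\Psi\xi\|<\rho$, where $\Psi$ is a real symmetric matrix and $\rho<B'\le1/\rho$. It says that multiplying both $B'$ and $\rho$ by $\kappa\le1$ multiplies this number by a factor $\gg\kappa^N$. Apply it to $\xi_1,\dots,\xi_{e-1}$ in turn. We find that a proportion $\gg\Theta^{-2^eK}$ of the tuples with all $|\xi_l|<\Theta_0$ satisfy \eqref{eq:multilinear} with
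$$\rho=\Theta_0^{e-1}/(B'_{s_1}\cdots B'_{s_e})\ll\Theta_0^{e-1}(\fq\Theta_1)^e/\Lambda_{i,\tau}.$$

The tuples for which the linear forms $\Phi_i(\xi_1,\dots,\xi_{e-1},\cdot)$ are dependent form a cone, whose intersection with the diagonal lies in $W$. It has codimension at least $\sigma$, so it contains a proportion $O(\Theta_0^{-\sigma})$ of the tuples. If $\varepsilon\sigma>2^dK$, some solution lies outside it. Cramer's rule then gives a positive integer $u_\tau\le\Theta_0^{re}$ such that the $\alpha_{i,\tau}$ with $d_i=e$ lie within $\Theta_0^{re}\Theta_1^e/\Lambda_{i,\tau}$ of $(u_\tau\fq^e)^{-1}\ZZ$. Replacing $u$ by $u^e\prod_\tau u_\tau$ proves $(*_{e-1})$.

Finally, use $(*_1)$. The linear forms contribute a phase $\sum_s\zeta_s\cdot y_s$. Here $\zeta_s$ is the coefficient vector of $\sum_{d_i=1}\alpha_{i,\tau}F_i$, with $\tau=\emptyset$ if $s=0$ and $\tau=\{s\}$ otherwise; note that $\Lambda_{i,\tau}=B_s$. Apply Poisson summation in each class modulo $\fq$ and integrate by parts. The sum is negligible unless every $\zeta_s$ lies within $\Theta_0\Theta_1/B_s$ of $\fq^{-1}\ZZ^N$. The linear $F_i$ are independent, so this gives the remaining approximations after multiplying $u$ by a fixed integer. For small $\varepsilon$ we conclude that $\alpha\in\mathfrak M(\Theta)$.
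\end{proof}

\subsection{Differencing in a level set}
Put $V_j=\mathsf V/\prod\Lambda_{i,\tau}$. This is the expected number of solutions of $\tilde P(y)=\mu$, and $V_0=B^{N-d}$.

\begin{lemma}\label{lem:count}
Let $0<\delta<1/10$, and let $\sigma$ be large in terms of $d,j,\delta$. Uniformly in $\mu\in\ZZ^R$,
\begin{equation}\label{eq:crude}
\sum_{\tilde P(y)=\mu}w(\bar y)\ll B^\delta V_j.
\end{equation}
If $q\nmid q_1\cdots q_j$ is a prime with $B^\delta\le q\le B^{1/(10\,d!)}$, and $\psi$ has period $q$, then
$$\sum_{\tilde P(y)=\mu}w(\bar y)\psi(y)\ll B^\delta V_j\bigg(q^{R-N(j+1)}\Big|\sum_{y\bmod q,\ \tilde P(y)\equiv\mu}\psi(y)\Big|+\frac1q\bigg).$$
\end{lemma}
\begin{proof}
The sums equal $\int S(\alpha)\e(-\alpha\cdot\mu)\,\mathrm d\alpha$. Take $\Theta=B^{\delta/(2R+1)}$, and take $K$ with $\Theta^K=B^{dR+1}$. By Lemma \ref{lem:Weyl}, the complement of $\mathfrak M(\Theta)$ contributes $O(V_j/B)$. For $M=1$ the measure of $\mathfrak M(\Theta)$ is $O(B^\delta/\prod\Lambda_{i,\tau})$, which gives \eqref{eq:crude}.

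Now let $M=q$. As $\Theta<q$, each centre is uniquely $\beta_1+\beta_2$, where $\beta_1$ has denominator at most $\Theta$ and $q^{d!}\beta_2\in\ZZ^R$. Moreover $s_\psi(\beta_1+\beta_2)=s_1(\beta_1)s_\psi(\beta_2)$. Insert \eqref{eq:major}, and bound the sum over $\beta_1$ and the integral over $\gamma$ trivially. What remains is $O(B^\delta V_j)$ times
$$\sum_{\beta_2}s_\psi(\beta_2)\e(-\beta_2\cdot\mu)=q^{d!(R-N(j+1))}\sum_{y\bmod q^{d!},\ \tilde P(y)\equiv\mu}\psi(y).$$
Modulo $q$, the system $\tilde P$ is obtained from $P$ by invertible scalings. By Lemmas \ref{lem:regular} and \ref{lem:cubes}, its Jacobian has rank $R$ outside a proportion $O(q^{R-\sigma})$ of the classes modulo $q$. If $\sigma>(d!+1)R$, the exceptional classes contribute $O(1/q)$, both here and in the normalised sum in the statement. Hensel's lemma identifies the contributions of the other classes.
\end{proof}

The next result is the key step. Nothing is assumed about $t_1,\dots,t_j$ beyond their size and period.

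\begin{proposition}\label{prop:vdC}
Let $j\ge2$ and $0<\delta<1/10$, and let $\sigma$ be large in terms of $d,j,\delta$. Let $q,q_1,\dots,q_j$ be as in Lemma \ref{lem:count}. Let $t,t_1,\dots,t_j:\ZZ^N\to[-1,1]$ have periods $q,q_1,\dots,q_j$ respectively. Fix a smooth compactly supported real function $w$ on $\RR^N$. Then, uniformly in $m\in\ZZ^r$ and $\zeta\in\RR^N$,
$$\sum_{F(x)=m}w(x/B)\e(\zeta\cdot x)\,t(x)t_1(x)\cdots t_j(x)\ll B^{N-d+\delta}\big(\Gamma_j(t,m)+q^{-1}\big)^{2^{-j}}.$$
\end{proposition}
\begin{proof}
For $0\le l\le j$ put $g_l(x)=w(x/B)\e(\zeta\cdot x)t(x)t_{l+1}(x)\cdots t_j(x)$, and
$$\Sigma_l=\sum_{y_0,\dots,y_l}\ \prod_{\omega\subset[l]}\mathcal C^{|\omega|}g_l\Big(y_0+\sum_{s\in\omega}q_sy_s\Big).$$
Here $\mathcal C$ is complex conjugation, and the sum is restricted by asking that all the vertices lie in $F^{-1}(m)$. We must bound $\Sigma_0$.

Let $l<j$ and $q'=q_{l+1}$. Group the non-zero terms of $\Sigma_l$ according to $y_1,\dots,y_l$ and $y_0\bmod q'$, and let $n_l$ be the number of groups. The factors $t_{l+1}$ are constant on each group. Apply the Cauchy--Schwarz inequality, writing the second copy of $y_0$ as $y_0+q'y_{l+1}$. This gives $|\Sigma_l|^2\le n_l\Sigma_{l+1}$.

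To bound $n_l$, let $y_0$ run over all points of $[0,B]^N$ in the given class modulo $q'$. Each group then gives $\gg(B/q')^N$ points $(y_0,\dots,y_l)$. At these points the $\tilde P_{i,\tau}$ with $|\tau|=d_i$ vanish, since they do not involve $y_0$. Each other $\tilde P_{i,\tau}$ is $O(\Lambda_{i,\tau})$ and lies in a class modulo $q'$ determined by $m$. Summing \eqref{eq:crude} over the possible values $\mu$, with a suitable non-negative weight, yields
$$n_l\ll B^\delta V_l\Big(\frac{q'}B\Big)^N\prod_{i}\ \prod_{\tau\subset[l],\ |\tau|<d_i}\frac{\Lambda_{i,\tau}}{q'}=B^\delta\frac{V_l^2}{V_{l+1}}.$$
Thus $|\Sigma_l/V_l|^2\ll B^\delta\,\Sigma_{l+1}/V_{l+1}$.

In $\Sigma_j$ the linear phase cancels, as $j\geq2$. Only a fixed smooth function of $\bar y$ and a function of period $q$ remain. Lemma \ref{lem:count} gives $\Sigma_j/V_j\ll B^\delta(\Gamma_j(t,m)+q^{-1})$. Combining these inequalities proves the result.
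\end{proof}

We will also apply this to the system $F=x_2$ in two variables, with $m=0$. Here $\sigma=\infty$, so any $\delta$ is allowed. For functions on $\ZZ$ we obtain
\begin{equation}\label{eq:vdC1}
\sum_{y\in\ZZ}w(y/U)\e(\zeta y)t(y)t_1(y)\cdots t_j(y)\ll U^{1+\delta}\big(\Gamma_j(t)+q^{-1}\big)^{2^{-j}},
\end{equation}
provided that all periods are at most $U^{1/10}$ and that the prime $q\geq U^\delta$ divides no $q_s$.

\subsection{Points on level sets}
Now take $j=0$. Let $w\ge0$ be supported away from $W$, and fix $\xi_0$ with $w(\xi_0)>0$. Let $\psi$ be the indicator function of a class $c$ modulo $M$, and put
$$N_c(m)=\sum_{F(x)=m,\ x\equiv c\bmod M}w(x/B)=\int S(\alpha)\e(-\alpha\cdot m)\,\mathrm d\alpha.$$

\begin{proposition}\label{prop:level}
Let $\sigma$ be large in terms of $d$.
\begin{enumerate}
\item If $0<\theta\le1/20$ is fixed and $M^{d!}\le B^\theta$, then $\int|S(\alpha)|\,\mathrm d\alpha\ll B^{N-d+(3r+1)\theta}$.
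\item Let $Q$ be divisible by all primes in a certain finite set depending only on $F$, and let $x_1\in\ZZ^N\setminus W$. There are a multiple $Q'$ of $Q$ with the same prime factors, a neighbourhood $\mathcal U$ of $F(\xi_0)$, and $\eta>0$ such that
$$N_c(m)\gg B^{N-d}M_1^{r-N}$$
under the following conditions. The modulus is $M=QM_1\le B^\eta$, with $M_1$ square-free and prime to $Q$. The class $c$ is $x_1$ modulo $Q$, and lies outside $W$ modulo each $p\mid M_1$. Finally $(m_i/B^{d_i})_i\in\mathcal U$, $m\equiv F(x_1)\bmod Q'$ and $m\equiv F(c)\bmod M_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $K=20(d+1)$. If $\Theta\ge M^{d!}$, then $\mathfrak M(\Theta)$ has measure $O(\Theta^{3r+1}B^{-d})$. So Lemma \ref{lem:Weyl} bounds the integral of $|S|$ over $\mathfrak M(\Theta^2)\setminus\mathfrak M(\Theta)$ by $O(B^{N-d}/\Theta)$. For $\Theta\geq B^{1/20}$ it gives the same bound on the whole complement of $\mathfrak M(\Theta)$. By repeated squaring, the complement of $\mathfrak M(B^\theta)$ contributes $O(B^{N-d-\theta})$. This proves (1).

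Let $\beta$ have exact denominator $u\ge M^{4\,d!}$, with $u$ large. Apply Lemma \ref{lem:Weyl} with $u^{10}$ in place of $B$ and $\Theta=u^{1/2}$. Then $\beta\notin\mathfrak M(\Theta)$, and evaluating $S(\beta)$ by Poisson summation gives
\begin{equation}\label{eq:complete}
s_\psi(\beta)\ll u^{-10(d+1)}.
\end{equation}
As $F$ is a submersion on the support of $w$, the push-forward of $w(x)\,\mathrm dx$ has a smooth density $\mathfrak J$, which is positive at $F(\xi_0)$. Its Fourier transform $I$ decays rapidly. Use \eqref{eq:major} on $\mathfrak M(B^{1/20})$, and complete the series by \eqref{eq:complete}. For $M^{d!}\le B^{1/80}$ we obtain
$$N_c(m)=B^{N-d}\Big(\mathfrak J\big((m_i/B^{d_i})_i\big)\prod_p\mathfrak s_p+O(B^{-1/20})\Big),$$
where $\mathfrak s_p$ is the $p$-adic density of solutions of $F(x)=m$ in the class $c$.

For $p\nmid M$, the bound \eqref{eq:complete} with $\psi=1$ gives $\mathfrak s_p=1+O(p^{-2})$ uniformly in $m$. The product of these factors is $\gg1$ if $Q$ is divisible by all small primes. For $p\mid M_1$, Hensel's lemma gives $\mathfrak s_p=p^{r-N}$. For $p\mid Q$, it gives $\mathfrak s_p\gg1$ when $m$ is $p$-adically close to $F(x_1)$. This proves (2) for small $\eta$.
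\end{proof}

\section{Frobenius classes at the prime divisors of \texorpdfstring{$F(x)$}{F(x)}}\label{sec:main}

\subsection{Set-up}
Let $Z$ and the covers $E_i\to D_i\setminus Z$, with groups $G_i$, be as in \S\ref{sec:layers}. Let $C_i\subset G_i$ be stable under conjugation and contain $1$. Let $A$ be a finite abelian group, and let $\lambda_i:C_i\to A$ be class functions with $\lambda_i(1)=0$. We represent rational points by primitive integer vectors. If $p\mid F_i(x)$ and $x\bmod p\notin Z$, write $\Frob_p(x)$ for the Frobenius class of $x\bmod p$ in $G_i$.

\begin{theorem}\label{thm:main}
There is a non-decreasing function $\sigma_0$ such that the following holds when $\sigma\ge\sigma_0(d)$. Let $x_0\in\PP^n(\QQ)\setminus D$. Let $S\ni\infty$ be a sufficiently large finite set of places, and let $\Omega_v\subset\PP^n(\QQ_v)$ be neighbourhoods of $x_0$ for $v\in S$. Then there are
$$\gg B^{n+1}(\log B)^{-\sum_i(1-|C_i|/|G_i|)}$$
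points $x\in\PP^n(\QQ)\setminus D$ with $H(x)\le B$ such that:
\begin{enumerate}
\item $x\in\Omega_v$ for $v\in S$, and $x\bmod p\notin Z$ for $p\notin S$;
\item if $p\notin S$ divides $F_i(x)$, then $p^2\nmid F_i(x)$ and $\Frob_p(x)\subset C_i$;
\item $\sum_i\sum_{p\notin S,\ p\mid F_i(x)}\lambda_i(\Frob_p(x))=0$.
\end{enumerate}
\end{theorem}

The proof occupies this section. Put
$$k=50\,d!,\qquad \delta=2^{-kd-2}/k,\qquad X=B^{1/k}.$$
Choose $\sigma_0(d)$ so that Proposition \ref{prop:level} holds, and so that Propositions \ref{prop:uniform} and \ref{prop:vdC} hold for cubes of dimension $kd-1$ and this $\delta$. No further condition on $\sigma$ will be imposed.

Put $\nu_i=F_i(x_0)$. In \eqref{eq:Kummer} take $4\mid\ell$. Let $\mathfrak f$ be a power of $\ell$ such that every element of $\ZZ[\zeta_\ell]$ which is $1$ modulo $\mathfrak f$ is an $\ell$th power at all places above $\ell$. Take $L$ Galois over $\QQ$, containing the $\ell$th roots of the $\nu_i$ and the ray class field of $\QQ(\zeta_\ell)$ modulo $\mathfrak f$. Let $\mathfrak c$ be the conductor of the maximal abelian subfield of $L$.

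We require $S$ to contain the primes dividing $\nu_1\cdots\nu_r$, those ramified in $L$, those of bad reduction for the data of \S\ref{sec:layers}, and those in Proposition \ref{prop:level}(2). We also require that, for $p\notin S$, some point of $\FF_p^N\setminus\widehat Z$ has all $F_i$ non-zero.

Choose $Q$, with prime factors in $S$, divisible by $4\mathfrak c\nu_1\cdots\nu_r\prod_{p\in S}p$ and such that $x\equiv x_0\bmod Q$ implies $x\in\Omega_p$ for all $p\in S$. Choose $x_1\equiv x_0\bmod Q$ outside $W$. Choose $\xi_0\in(-1,1)^N\setminus W$ close to a positive multiple of $x_0$, so that $F_i(\xi_0)$ has the sign of $\nu_i$. Take $0\le w\le1$ with $w(\xi_0)>0$, supported in a small ball in $(-1,1)^N\setminus W$ which maps into $\Omega_\infty$. Let $Q'$ and $\mathcal U$ be given by Proposition \ref{prop:level}.

Let $p_0>\max (S\setminus\{\infty\})$ be a large constant, and let $\Pi$ be the product of the primes $p\le p_0$ outside $S$. Implied constants are independent of $p_0$ unless indicated, and $B$ is large in terms of $p_0$. Let $\eta>0$ be small.

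Let $a=(a_1,\dots,a_r)$ be positive integers such that $M_1=\Pi a_1\cdots a_r$ is square-free and prime to $Q$, and let $c$ be a class modulo $M=QM_1$. We call $(a,c)$ \emph{admissible} if:
\begin{itemize}
\item $M\le B^\eta$ and $c\equiv x_1\bmod Q$;
\item for $p\mid M_1$ we have $c\bmod p\notin\widehat Z$, and $p\mid F_i(c)$ if and only if $p\mid a_i$;
\item $a_i\equiv1\bmod Q'$, and the Jacobi symbol $\big(\frac{F_i(c)}{a_j}\big)$ is $1$ for all $i\ne j$.
\end{itemize}

\subsection{Power residue symbols}
Let $\mathscr Q$ be the set of primes in $[X^{1/2},X^2]$ which split completely in $L$. Each $q\in\mathscr Q$ is the norm of some $\varpi_q\in\ZZ[\zeta_\ell]$ with $\varpi_q\equiv1\bmod\mathfrak f$. After multiplying by a suitable unit, all conjugates of $\varpi_q$ are $O(q^{1/\varphi(\ell)})$. The next estimate uses a method going back to Heilbronn \cite{Hei}.

\begin{lemma}\label{lem:bilinear}
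Suppose that $(e,e')$ is neither $(0,0)$ nor $(\ell/2,\ell/2)$ modulo $\ell$. There is $\varepsilon>0$ such that, for bounded coefficients and $X^{1/2}\le X_1,X_2\le X^2$,
$$\sum_{\substack{q,q'\in\mathscr Q,\ q\ne q'\\ q\le X_1,\ q'\le X_2}}\alpha_q\beta_{q'}\Big(\frac{q'}{\varpi_q}\Big)_\ell^e\Big(\frac q{\varpi_{q'}}\Big)_\ell^{e'}\ll X_1X_2B^{-\varepsilon}.$$
\end{lemma}
\begin{proof}
By the reciprocity law \cite[Thm.~VI.8.3]{Neu}, the product of symbols is $\chi_q(\varpi_{q'})$, where $\chi_q$ is the character of $(\ZZ[\zeta_\ell]/q)^\times$, extended by zero, given by
$$\chi_q(\xi)=\Big(\frac{\mathrm N\xi}{\varpi_q}\Big)_\ell^e\Big(\frac\xi q\Big)_\ell^{e'}=\prod_{t\in(\ZZ/\ell)^\times}\Big(\frac\xi{\gamma_t^{-1}\varpi_q}\Big)_\ell^{et+e'}.$$
Here $\gamma_t$ is the automorphism $\zeta_\ell\mapsto\zeta_\ell^t$. By hypothesis $et+e'\not\equiv0\bmod \ell$ for $t=1$ or $t=-1$, so $\chi_q$ is non-trivial.

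Call the sum $\Sigma$ and let $h=12\varphi(\ell)$. H\"older's inequality and multiplicativity give
$$|\Sigma|^h\ll X_1^{h-1}\sum_\xi\Big|\sum_q\alpha_q'\chi_q(\xi)\Big|,$$
where $|\alpha'_q|\le1$ and $\xi$ runs over a box in $\ZZ[\zeta_\ell]$ of side $\asymp X_2^{12}\geq X_1^3$. For $q\ne q_1$, the character $\chi_q\overline{\chi_{q_1}}$ sums to zero over every cube of side $qq_1$. Its sum over the box is therefore $O(X_2^h/X_1)$. The Cauchy--Schwarz inequality now gives $|\Sigma|^h\ll X_1^{h-1/2}X_2^h$.
\end{proof}

\subsection{The large primes}
Let $(a,c)$ be admissible. Let $\qq=(q_{is})$ run over the tuples of primes of $\mathscr Q$ indexed by $1\le i\le r$ and $1\le s\le kd_i$. Put
$$b_i=\prod_sq_{is},\qquad m_i=\nu_ia_ib_i,\qquad \mathcal N(a,c)=\sum_\qq N_c(m).$$
Thus $\mathcal N(a,c)$ is a weighted count of pairs $(x,\qq)$, in which each $x$ occurs $O(1)$ times. Call a pair \emph{degenerate} if the $q_{is}$ are not distinct, or if $x\bmod q_{is}\in\widehat Z$ for some $i,s$. Let $\mathcal N^*(a,c)$ be the contribution of the non-degenerate pairs with $\Frob_{q_{is}}(x)=1$ for all $i,s$.

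\begin{proposition}\label{prop:large}
There are $\gamma,\varepsilon>0$ such that, for all small enough $\eta$ and all admissible $(a,c)$,
$$\mathcal N^*(a,c)\ge\gamma\,\mathcal N(a,c)-O(B^{N-\varepsilon}).$$
\end{proposition}
\begin{proof}
For a degenerate pair there is $q\in\mathscr Q$ such that $x\bmod q\in\widehat Z$ or $q^2$ divides some $F_i(x)$. These conditions have density $O(q^{-2})$, and $q^2<B$. So there are $O(B^NX^{-1/2})$ degenerate pairs, and we may include or omit them as convenient.

Let $\kappa(\qq)$ be $1$ if $m_j$ is a non-zero $\ell$th power modulo $q_{is}$ whenever $j\ne i$, and $0$ otherwise. By \eqref{eq:Kummer} and \eqref{eq:decomp}, for a non-degenerate pair the indicator function of the Frobenius conditions is at least
\begin{equation}\label{eq:expand}
\kappa(\qq)\prod_{i,s}\Big(\frac1{|J_i|}+t_{ii}(x;q_{is})+\sum_{j\ne i}t_{ij}\big((m_l)_{l\ne i};q_{is}\big)\Big).
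\end{equation}
We sum this over all pairs with distinct $q_{is}$ and expand the product.

\smallskip
\textbf{Step 1: The top layer.} Take a term containing a factor $t_{ii}(x;q)$ with $q=q_{is}$. Fix $\qq$. Write the condition $x\equiv c\bmod M$ as an average of additive characters and apply Proposition \ref{prop:vdC}. The sum over $x$ is
$$\ll B^{N-d+\delta}\big(\Gamma_{kd-1}(t_{ii}(\cdot\,;q),m)+q^{-1}\big)^{2^{1-kd}}.$$
Only tuples with all $m_j\ll B^{d_j}$ occur. There are $O(B^{d_i})$ choices of the primes dividing $b_i$. Given these, each class of $(m_j)_{j\ne i}$ in $(\FF_q^\times)^{r-1}$ arises from $O(B^{d-d_i}/q^{r-1})$ choices of the other primes. Now apply H\"older's inequality and Proposition \ref{prop:uniform}(1). As
\begin{equation}\label{eq:saving}
(q^{-1/2})^{2^{1-kd}}\le B^{-2\delta},
\end{equation}
the total contribution is $O(B^{N-\delta})$.

\smallskip
\textbf{Step 2: Passing to the values.} Every remaining term is a bounded function $g(\qq)$. Split the primes into dyadic ranges, retaining those in which all $b_i\ll B^{d_i}$. For each set of ranges,
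$$\sum_\qq g(\qq)N_c(m)=\int S(\alpha)\widehat g(\alpha)\,\mathrm d\alpha,\qquad \widehat g(\alpha)=\sum_\qq g(\qq)\e(-\alpha\cdot m).$$
By Proposition \ref{prop:level}(1), a term is acceptable if $\widehat g(\alpha)\ll B^{d-\varepsilon'}$ uniformly in $\alpha$, with $\varepsilon'>0$ independent of $\eta$. In $\widehat g$, tuples with a repeated prime contribute $O(B^dX^{-1/2})$. Since $\nu_j$ is an $\ell$th power modulo every prime of $\mathscr Q$, we may also expand
\begin{equation}\label{eq:kappa}
\kappa(\qq)=\ell^{-(r-1)kd}\sum_{(e_{isj})\bmod\ell}\ \prod_{i,s}\prod_{j\ne i}\Big(\frac{a_jb_j}{\varpi_{q_{is}}}\Big)_\ell^{e_{isj}}.
\end{equation}

\smallskip
\textbf{Step 3: The middle layer.} Suppose that $g$ contains a factor $t_{ij}(\cdot\,;q)$ with $j\ne i$ and $q=q_{is}$. Fix the exponents in \eqref{eq:kappa}, and fix distinct values for all primes whose first index is not $j$. Write $b_j=vy$, where $v=q_{j1}q_{j2}q_{j3}q_{j4}$. Then $v\le V$ and $y\le U$, where $V\ge X^2\geq q$, $U\ge X^{23}$ and $UV\ll B^{d_j}$.

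Each factor of \eqref{eq:expand} or \eqref{eq:kappa} attached to a prime $q_{js'}$ now depends on that prime alone, because it does not involve $m_j$. The other power residue symbols are multiplicative in $b_j$. So, up to a bounded factor, the sum over the primes dividing $b_j$ has the form
$$\Sigma=\sum_{y\le U}\sum_{v\le V}\alpha'_y\beta'_v\,\e(\zeta vy)\,t(vy)\prod_lt_l(vy),\qquad t(y)=t_{ij}(\nu_ja_jy,u';q).$$
Here the coefficients are bounded, $u'=(m_l)_{l\ne i,j}$, and the $t_l$ are real, bounded by $1$, and periodic modulo the other fixed primes. We add constant functions so that there are $kd-1$ of them.

Apply the Cauchy--Schwarz inequality in $y$, with a smooth majorant. Then apply \eqref{eq:vdC1} with $\delta/d$ in place of $\delta$. This gives
$$|\Sigma|^2\ll B^\delta U^2\sum_{v,v'\le V}\Big(\Gamma_{kd-1}\big(y\mapsto t(vy)t(v'y)\big)+q^{-1}\Big)^{2^{1-kd}}.$$
Each class modulo $q$ contains $O(V/q)$ values of $v$, and $t(vy)=0$ if $q\mid v$. Sum over the fixed primes as in Step 1, using Proposition \ref{prop:uniform}(2) and \eqref{eq:saving}. We obtain $\widehat g(\alpha)\ll B^{d-\delta/2}$.

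\smallskip
\textbf{Step 4: The bottom layer.} Only the term $\kappa(\qq)\prod_i|J_i|^{-kd_i}$ is left. Take a summand of \eqref{eq:kappa} and two primes $q=q_{is}$, $q'=q_{js'}$ with $i\ne j$. When the other primes are fixed, its contribution to $\widehat g(\alpha)$ has the shape of Lemma \ref{lem:bilinear}, with $(e,e')=(e_{isj},e_{js'i})$. Indeed, $\e(-\alpha\cdot m)$ is a product of functions of the separate $m_l$.

So the summand is acceptable unless $e_{isj}=e_{js'i}\in\{0,\ell/2\}$ for all $i\ne j$ and all $s,s'$. In that case it is a product, over some set of pairs $i<j$, of the Jacobi symbols
$$\Big(\frac{a_jb_j}{b_i}\Big)\Big(\frac{a_ib_i}{b_j}\Big).$$
We claim that each of these is $1$ when $N_c(m)\neq0$. The $a_i$ and $b_i$ are positive, pairwise coprime and $1$ modulo $4$. Admissibility gives $(\frac{\nu_i}{a_j})=1$ and $(\frac{m_i}{a_j})=(\frac{F_i(c)}{a_j})=1$. Hence $(\frac{b_i}{a_j})=(\frac{a_i}{a_j})$, and quadratic reciprocity yields
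$$\Big(\frac{a_jb_j}{b_i}\Big)\Big(\frac{a_ib_i}{b_j}\Big)=\Big(\frac{b_i}{a_j}\Big)\Big(\frac{b_j}{a_i}\Big)=\Big(\frac{a_i}{a_j}\Big)\Big(\frac{a_j}{a_i}\Big)=1.$$
The proposition follows with $\gamma=2^{r(r-1)/2}\ell^{-(r-1)kd}\prod_i|J_i|^{-kd_i}$.
\end{proof}

We next bound $\mathcal N(a,c)$ from below. Put $G=\Gal(L(\zeta_{Q'})/\QQ)$. For a conjugacy class $C\subset G$, let $\Psi_C(y;\mu,b)$ count the primes $p\le y$ with Frobenius class $C$ and $p\equiv b\bmod\mu$. Murty and Murty \cite{MM} proved that there is $\vartheta>0$ such that, for every $K$,
$$\sum_{\substack{\mu\le x^\vartheta\\ (\mu,Q)=1}}\ \max_{(b,\mu)=1}\ \max_{y\le x}\Big|\Psi_C(y;\mu,b)-\frac{|C|}{|G|}\frac{\mathrm{Li}(y)}{\varphi(\mu)}\Big|\ll\frac x{(\log x)^K}.$$
Call a modulus $\mu\le B^\eta$ prime to $Q$ \emph{good} if the difference above is at most $y/(\varphi(\mu)\log^2B)$ in absolute value, for all $C$, $b$ and $y\in[X^{1/2},X^2]$. Applying the theorem in dyadic ranges shows that, for small $\eta$ and every $K$,
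\begin{equation}\label{eq:bad}
\sum_{\mu\text{ not good}}\mu^{-1}\ll(\log B)^{-K}.
\end{equation}

\begin{lemma}\label{lem:lower}
If $(a,c)$ is admissible and all the $M_1/a_i$ are good, then
$$\mathcal N(a,c)\gg\frac{B^N}{M_1^N(\log B)^r}\Big(\frac\Pi{\varphi(\Pi)}\Big)^r.$$
\end{lemma}
\begin{proof}
Proposition \ref{prop:level}(2) applies if each $b_i$ satisfies three conditions. The ratio $a_ib_i/B^{d_i}$ must lie in a fixed interval of positive reals; $b_i$ must lie in a given invertible class modulo $M_1/a_i$; and $b_i\equiv F_i(x_1)/\nu_i\bmod Q'$.

Choose the $q_{is}\in\mathscr Q$ with $s\ge2$ between $X^{1-1/(4kd)}$ and $X^{1+1/(4kd)}$. Then $q_{i1}$ is confined to an interval inside $[X^{1/2},X^2]$, whose length and endpoints are $\asymp B^{d_i}/(a_i\prod_{s\ge2}q_{is})$. It is also confined to given invertible classes modulo $M_1/a_i$ and $Q'$. The latter class acts trivially on $L\cap\QQ(\zeta_{Q'})$, since the other primes split in $L$ and $F_i(x_1)/\nu_i\equiv1\bmod\mathfrak c$. It is therefore induced by an element of $G$ which is trivial on $L$.

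As $M_1/a_i$ is good, we get the expected order of magnitude for the number of $q_{i1}\in\mathscr Q$. The reciprocals of the other primes have sum $\gg1$, by Chebotarev's theorem. So there are $\gg B^{d_i}/(a_i\varphi(M_1/a_i)\log B)$ choices of $(q_{is})_s$. It remains to note that $a_i\varphi(M_1/a_i)\le M_1\varphi(\Pi)/\Pi$.
\end{proof}

\subsection{The small primes}
We need the following weak form of a zero-sum theorem of Olson \cite{Ols}.

\begin{lemma}\label{lem:walk}
Take finitely many independent random variables with values in a finite abelian group $A'$, each of which is zero with probability at least $1/2$. Then their sum is zero with probability at least $2^{-|A'|}$.
\end{lemma}
\begin{proof}
Each variable can be realised as $\epsilon g$, where $\epsilon\in\{0,1\}$ is uniform and independent of $g\in A'$. Condition on the values $g$, and add the variables one at a time. The support of the partial sum always contains $0$. If it is invariant under the next $g$, then the least positive probability does not decrease. Otherwise the support grows, and this probability is at worst halved. The support can grow fewer than $|A'|$ times.
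\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a class modulo $Q\Pi$ which is $x_1$ modulo $Q$ and which, modulo each $p\mid\Pi$, avoids $\widehat Z$ and the zeros of the $F_i$. Let $y=B^{\eta'}$, where $\eta'>0$ is small in terms of $\eta$. For $p_0<p\le y$, let $\mathcal R_p$ be the set of $c_p\in\FF_p^N\setminus\widehat Z$ at which some $F_i$ vanishes, with Frobenius class in $C_i$. The index $i$ is then unique. Put $\rho_p=|\mathcal R_p|/p^N\ll1/p$. The Lang--Weil estimates, as recalled in \S\ref{sec:covers}, and Chebotarev's theorem give
$$\sum_{p_0<p\le y}\rho_p=\sum_i\frac{|C_i|}{|G_i|}\log\log B+O_{p_0}(1).$$
It therefore suffices to find $\gg\mathcal W$ points for one value of $p_0$, where
$$\mathcal W=\frac{B^N}{\Pi^N(\log B)^r}\Big(\frac\Pi{\varphi(\Pi)}\Big)^r\prod_{p_0<p\le y}(1+\rho_p).$$

We choose $(a,c)$ at random. Independently for each $p\in(p_0,y]$, omit $p$ with probability $1/(1+\rho_p)$. Otherwise choose $c_p\in\mathcal R_p$ uniformly, and make $p$ a factor of the $a_i$ for which $F_i(c_p)=0$. Together with the fixed class modulo $Q\Pi$, this defines a pair $(a,c)$. Its probability is $(a_1\cdots a_r)^{-N}\prod_p(1+\rho_p)^{-1}$.

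To the choice $c_p$ attach an element of
$$A'=A\times\big((\ZZ/Q')^\times\big)^r\times\{\pm1\}^{r(r-1)}.$$
It records $\lambda_i(\Frob_{c_p})$ in $A$, the class of $p$ in position $i$, and the symbols $(\frac{F_j(c_p)}p)$ in the positions $(j,i)$ for $j\neq i$. Its other entries are trivial, and an omitted prime gets the identity. By Lemma \ref{lem:walk}, these elements sum to the identity with probability at least $2^{-|A'|}$.

The expectation of $\log(a_1\cdots a_r)$ is $O(\log y)$. So for small $\eta'$, the probability that $M>B^\eta$ is at most $2^{-|A'|-1}$. The probability that $M_1/a_i=\mu$ is $O_{p_0}(C^{\omega(\mu)}/\mu)$, where $C$ is a constant and $\omega$ counts prime factors. By \eqref{eq:bad} and the Cauchy--Schwarz inequality, the moduli which are not good have total probability $o(1)$. Hence, with probability $\gg1$, the pair $(a,c)$ is admissible, all $M_1/a_i$ are good, and the values $\lambda_i(\Frob_{c_p})$ sum to zero.

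There are at most $B^{(N+r)\eta}$ admissible pairs. For small $\eta$, Proposition \ref{prop:large} and Lemma \ref{lem:lower} thus give
$$\sum\mathcal N^*(a,c)\gg\mathcal W,$$
the sum being over the pairs just described. A vector $x$ counted here determines $(a,c)$, because $a_i$ is the part of $F_i(x)$ composed of primes in $(p_0,y]$. So we have $\gg\mathcal W$ distinct vectors $x\in[-B,B]^N$.

It remains to discard those with $x\bmod p\in\widehat Z$ for some $p\notin S$. Such a prime exceeds $p_0$ and does not divide $M$. Let $z=(\log B)^{r+1}$. By the geometric sieve \cite[Thm.~3.3]{Bha}, the primes $p>z$ account for $O(B^N/z+B^{N-1})=o(\mathcal W)$ vectors.

For $p_0<p\le z$ and given $(a,c)$, the vector $x$ lies in one of $O(p^{N-2})$ classes modulo $Mp$. Moreover $F_1(x)\cdots F_r(x)$ has no prime factor $p'<X^{1/2}$ with $p'\nmid Mp$. Such a prime $p'$ excludes a proportion $r/p'+O(p'^{-3/2})$ of the residue classes. An upper bound sieve \cite[Ch.~6]{IK} bounds the number of these $x$ by
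$$\ll\frac1{p^2}\cdot\frac{B^N}{M_1^N(\log B)^r}\Big(\frac{M_1}{\varphi(M_1)}\Big)^r.$$
The expectation of $\prod_i(a_i/\varphi(a_i))^r$ is $O(1)$. Summing over $(a,c)$ and $p$ therefore gives $O(\mathcal W/p_0)$. For large $p_0$, we are left with $\gg\mathcal W$ vectors.

These vectors are primitive, since $0\in\widehat Z$ and $x\equiv x_0\bmod Q$. They satisfy (1) by construction. They satisfy (2) and (3) because $F_i(x)=\nu_ia_ib_i$ with $a_ib_i$ square-free, and the primes dividing $b_i$ have trivial Frobenius class.
\end{proof}

\section{Fibrations over projective space}\label{sec:apps}

\subsection{Proof of Theorem \ref{thm:BM}}
The upper bound follows from \eqref{eq:upper}. For the lower bound we use local arguments from the fibration method \cite{Har}. Let $x_0$ be the given point, and let $Y^{\mathrm{sm}}$ be the smooth locus of $\pi$. Over a dense open set, $\pi$ is smooth with geometrically integral fibres. Let $D'$ be a divisor in its complement, or a component of $D$. Away from a closed set $Z$ of codimension two, the restriction of $Y^{\mathrm{sm}}$ to $D'$ is smooth with geometrically integral fibres over a finite \'etale cover of $D'$. The geometric generic fibre of this cover is the set $I_{D'}$ of geometric components of multiplicity one of $Y_{D'}$. We enlarge $Z$ to contain the singular locus of $D$ and the components of the above complement which are not divisors.

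Let $p$ be large and suppose that $x\bmod p\notin D\cup Z$. As $\delta_{D'}(\pi)=1$ for $D'\not\subset D$, the fibre of $Y^{\mathrm{sm}}$ over $x\bmod p$ has a geometrically integral component. So $Y_x(\QQ_p)\ne\emptyset$ by the Lang--Weil estimates and Hensel's lemma. The classes in $\mathscr A$ extend to an integral model of $\pi^{-1}(\PP^n\setminus D)$, so they vanish at all points of $Y_x(\QQ_p)$.

Put $A=\Hom(\mathscr A,\QQ/\ZZ)$, and let $Y_i$ be the restriction of $Y^{\mathrm{sm}}$ to $D_i\setminus Z$. The residues of $\mathscr A$ define an $A$-torsor $\tilde Y_i\to Y_i$. After enlarging $Z$, the scheme $\tilde Y_i$ is also smooth with geometrically integral fibres over a finite \'etale cover of $D_i\setminus Z$. Let $E_i$ be a connected Galois cover which splits this cover. Its group $G_i$ acts on the geometric generic fibre $\tilde I_i$ of the finite cover. The action commutes with $A$, and $\tilde I_i/A=I_{D_i}$.

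Let $C_i$ be the set of elements with a fixed point on $I_{D_i}$, so that $|C_i|/|G_i|=\delta_{D_i}(\pi)$. For $g\in C_i$, choose $\lambda_i(g)\in A$ which agrees with $g$ on some element of $\tilde I_i$. We can do this so that $\lambda_i$ is a class function and $\lambda_i(1)=0$.

Suppose that $p$ is large and divides $F_i(x)$ exactly once, that $x\bmod p\notin Z$, and that $\Frob_p(x)$ is the class of $g\in C_i$. Apply the Lang--Weil estimates to the corresponding twist of $\tilde Y_i$. They give a point of $Y_i(\FF_p)$ over $x\bmod p$ whose Frobenius element in $A$ is $\lambda_i(g)$. It lifts to a point $y_p\in Y_x(\QQ_p)$, which meets $Y_i$ transversally. By the functoriality of residues \cite[Thm.~3.7.5]{CTS}, we have
$$\inv_p\beta(y_p)=\pm\lambda_i(g)(\beta)\qquad\text{for all }\beta\in\mathscr A,$$
with a sign depending only on conventions.

Take $S$ so large that $x_0\bmod p\notin D$ for $p\notin S$. The local invariants of the given adelic point of $Y_{x_0}$ then sum to zero over $S$. By the implicit function theorem, there are neighbourhoods $\Omega_v$ of $x_0$ over which the fibres have $\QQ_v$-points with the same invariants. For each $x$ provided by Theorem \ref{thm:main} we have now constructed an adelic point of $Y_x$. It is orthogonal to $\mathscr A$ by condition (3). \qed

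\subsection{Proof of Theorem \ref{thm:LS} and Corollary \ref{cor:Serre}}
Discard the components of $D$ with $\delta_{D_i}(\pi)=1$. The given smooth fibre then lies over a point outside $D$, since all nearby fibres are smooth and geometrically integral. If no component remains, take for $D$ a hyperplane avoiding this point.

For independent hyperplanes we have $\sigma=\infty$. If $D$ has strict normal crossings, then $W$ meets $F_1=\dots=F_r=0$ at most in the origin. As $W$ is empty or a cone, this gives $\sigma\ge n+1-r$. So Theorem \ref{thm:LS} follows from Theorem \ref{thm:BM} with $\mathscr A=0$ and from \eqref{eq:upper}, on taking $n_0(d)=\sigma_0(d)+d$.

For Corollary \ref{cor:Serre}, let $\pi$ be a smooth proper model of the fibre product over $U$ of Brauer--Severi schemes representing the elements of $\br$. Then $\delta_{D'}(\pi)=1/|\partial_{D'}(\br)|$ for all $D'$ by \cite[\S2.4]{LRS}. The fibre over $x\in U(\QQ)$ is everywhere locally soluble if and only if $x\in U(\QQ)_\br$. Only $O(B^n)$ points lie outside $U$, so Theorem \ref{thm:LS} applies. \qed

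\subsection{Proof of Corollary \ref{cor:norm}}
Let $Z$ contain the locus where $g_x$ has no simple root, and the locus where both $F$ and the discriminant of $g_x$ vanish. Let $C\subset S_e$ consist of the permutations whose cycle lengths have no common prime factor. Let $p$ be large, with $x\bmod p\notin Z$.

If $p\nmid F(x)$, then $F(x)$ is a local norm, because $K_x\otimes\QQ_p$ has an unramified field as a factor. If $p$ divides $F(x)$ exactly once, then $K_x\otimes\QQ_p$ is unramified, with residue degrees the cycle lengths of $\Frob_p(x)$. In this case $F(x)$ is a local norm if and only if $\Frob_p(x)\subset C$. This excludes on average a proportion $\Delta_e/p$ of the classes modulo $p^2$, and the large sieve gives the upper bound, as in \cite{Ser90} and \cite[\S4]{LS16}.

Being a local norm is an open condition at each place of $S$. So Theorem \ref{thm:main}, with $G_1=S_e$ and $C_1=C$, gives the required number of $x$ for which $F(x)$ is a norm everywhere locally. Outside a thin set, $K_x$ is a field whose Galois closure has group $S_e$. The Hasse norm principle holds for such fields \cite{Vos}, and thin sets are negligible. \qed

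\end{document}
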